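# Symmetry breaking and restoration in the weakly coupled continuous random-field Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We locate the phase boundary of the lattice Landau–Ginzburg model with additive Gaussian disorder in dimensions $d\ge3$, at weak quartic coupling $\lambda_0$ and any fixed disorder strength $\sigma$. Let $m_*^2$ solve the one-loop gap equation built from the propagator $1/(p^2+m^2)+\sigma^2/(p^2+m^2)^2$. For $d\ge4$ we prove that the transition occurs at $m_0^2=-(1+o(1))m_*^2$. Below this value the symmetry is broken. Above it the state is unique and correlations decay exponentially. For $d=3$ the same holds up to constant factors, with $m_*^2\asymp(\lambda_0\sigma^2)^{2/3}$. For $d\ge4$ we also prove that the correlation functions of the interacting symmetric phase converge to the above propagator, with renormalized mass $m_0^2+m_*^2$. The results are nonperturbative and cover the regime $\sigma^2\gg|m_0^2|$.

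PACS numbers: 05.50.+q, 75.10.Nr

## 1. Introduction

The random-field Ising model (RFIM) is the basic example of a ferromagnet in which frozen impurities compete with order. Its Hamiltonian is $H=-J\sum_{\langle ij\rangle}S_iS_j-\sum_ih_iS_i$, with $S_i=\pm1$ and independent centred Gaussian fields $h_i$. Imry and Ma [2] predicted that order survives a weak field exactly when $d\ge3$. This was proved in Refs. [3–5], and Ding and Zhuang [6] later found a short Peierls argument for $d\ge3$. Order persists below the pure critical temperature if the field is weak enough [7]. Correlations decay exponentially in a strong field [8] and above the pure critical temperature [9].

Less is known for soft spins. Külske [10] proved order in the random-field $\phi^4$ model for weak bounded fields and deep wells, with correlation length below the lattice spacing. Recent extensions of Ref. [6] rest on a microscopic Peierls condition [11, 12]. None of these works locates the transition at a fixed field strength. Perturbation theory gives a $1/p^4$ propagator and upper critical dimension six [13], and the weak-coupling scaling in $d=3$ has been discussed heuristically [14].

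Heymans, Svaiter, Svaiter and Macêdo [1] studied this model through the integer moments of the partition function. At weak disorder they obtained the tree-level propagator
$$\frac1{p^2+m_0^2}+\frac{\sigma^2}{(p^2+m_0^2)^2}.$$
At strong disorder they found shifted vacua and only massive modes, and suggested a symmetry-restoration transition. They left open both the interacting analysis and the regime $\sigma^2\gg m_0^2$, where their series does not apply.

In this work we treat that regime at weak coupling. We prove that the transition exists, locate it, and determine the propagator on its symmetric side. The gap equation below is the familiar Hartree approximation. To our knowledge, the proof that it gives the true phase boundary is new.

Several tools are borrowed. We use the joint flip of spins and fields [6], the coarse graining of Fisher, Fröhlich and Spencer [15], and a Hubbard–Stratonovich field that makes the action convex, as in Ref. [16]. We subtract the free solution as in Refs. [17, 18], and use coupled Langevin dynamics [19] with local bounds of the type found in Ref. [20]. Field shifts and disagreement percolation appear in Refs. [21, 22], and cluster swapping in Ref. [23].

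Let us now fix the model. On $\mathbb Z^d$, $d\ge3$, the action is
$$S(\phi,h)=\frac12\sum_{\langle xy\rangle}(\phi_x-\phi_y)^2+\sum_x\Big(\frac{m_0^2}{2}\phi_x^2+\frac{\lambda_0}{4!}\phi_x^4-h_x\phi_x\Big),\tag{1}$$
where the $h_x$ are independent centred Gaussians of variance $\sigma^2$. A *quenched state* is a measurable family of Gibbs measures $\langle\cdot\rangle$, indexed by $h$, with $\sup_x\mathbb E\langle\phi_x^2\rangle<\infty$. With $\hat p^2=\sum_i(2-2\cos p_i)$, define $m_*>0$ by
$$m_*^2=\frac{\lambda_0}2I(m_*^2),\qquad I(\mu)=\int_{[-\pi,\pi]^d}\frac{d^dp}{(2\pi)^d}\Big[\frac1{\hat p^2+\mu}+\frac{\sigma^2}{(\hat p^2+\mu)^2}\Big].\tag{2}$$
The solution is unique because $I$ decreases. As $\lambda_0\to0$,
$$m_*^2\sim\begin{cases}(\lambda_0\sigma^2/16\pi)^{2/3},&d=3,\\ (\lambda_0\sigma^2/32\pi^2)\log(1/\lambda_0),&d=4,\\ \lambda_0I(0)/2,&d\ge5.\end{cases}\tag{3}$$

**Theorem 1.** *Fix $d\ge3$, $\sigma>0$ and $\eta\in(0,1)$. There are positive constants $\varepsilon_0,c,C$ and $\theta_-<1<\theta_+$, with $\theta_\pm=1\pm\eta$ when $d\ge4$, such that the following holds for all small $\lambda_0$.*

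*(a) If $-\varepsilon_0^2\le m_0^2\le-\theta_+m_*^2$, there are two translation-covariant quenched states with*
$$\pm\,\mathbb E\langle\phi_0\rangle^\pm\ge(1-\eta)\big(6|m_0^2+m_*^2|/\lambda_0\big)^{1/2}.\tag{4}$$

*(b) If $-\theta_-m_*^2\le m_0^2\le m_*^2$, the quenched state is unique, $\mathbb E\langle\phi_0\rangle=0$, and*
$$\big|\mathbb E\langle\phi_0;\phi_x\rangle\big|+\big|\mathbb E[\langle\phi_0\rangle\langle\phi_x\rangle]\big|\le m_*^{-C}e^{-cm_*|x|}.\tag{5}$$

For $m_0^2>m_*^2$ the action is uniformly convex and uniqueness is classical.

**Theorem 2.** *Let $d\ge4$ and $m_0^2=-\theta m_*^2$, with $\sigma>0$ and $\theta\in[-1,1)$ fixed. For real $f\in C_c^\infty(\mathbb R^d)$ put $\phi_f=m_*^{d/2}\sum_xf(m_*x)\phi_x$. As $\lambda_0\to0$,*
$$m_*^2\,\mathbb E\langle\phi_f;\phi_f\rangle\to\int\frac{d^dp}{(2\pi)^d}\frac{|\hat f(p)|^2}{p^2+1-\theta},\qquad m_*^4\,\mathbb E\big[\langle\phi_f\rangle^2\big]\to\int\frac{d^dp}{(2\pi)^d}\frac{\sigma^2|\hat f(p)|^2}{(p^2+1-\theta)^2},\tag{6}$$
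*and $m_*^2\langle\phi_f\rangle$ is asymptotically Gaussian.*

## 2. Stochastic quantization method

We move to the lattice $\varepsilon\mathbb Z^d$, where $\varepsilon$ is small and will be either $|m_0|$ or $m_*$. Write $\int=\varepsilon^d\sum$, and let $\nabla$, $\Delta$, $(\cdot,\cdot)$ and $\|\cdot\|$ be the corresponding gradient, Laplacian, scalar product and $L^2$ norm. Putting $\phi=\varepsilon(6/\lambda_0)^{1/2}\varphi$ gives
$$S=\frac1\tau\int\Big[\frac12|\nabla\varphi|^2-\frac\theta2\varphi^2+\frac14\varphi^4-\xi\varphi\Big].\tag{7}$$
Here $\xi$ is a white noise of intensity $s^2$, meaning $\mathbb E(\xi,f)^2=s^2\|f\|^2$, and
$$\theta=-\frac{m_0^2}{\varepsilon^2},\qquad\tau=\frac{\lambda_0}6\varepsilon^{d-4},\qquad s^2=\frac{\lambda_0\sigma^2}6\varepsilon^{d-6}.\tag{8}$$
Thus $s^2$ is the Ginzburg parameter, and $\tau=s^2\varepsilon^2/\sigma^2\le s^2$. In a box with fixed boundary values, the Gibbs measure is invariant under
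$$\partial_t\varphi=\Delta\varphi+\theta\varphi-\varphi^3+\xi+\sqrt{2\tau}\,\dot B,\tag{9}$$
where $\dot B$ is space-time white noise. By the FKG inequality, the measure is stochastically increasing in the field and in the boundary values.

Constants depend only on $d,\sigma,\eta$ and on displayed exponents, unless stated otherwise. Lengths are rounded to multiples of $\varepsilon$. Unit cubes belong to a fixed partition, and $\|\cdot\|_S$ is the $L^2(S)$ norm.

Let $G=(1-\Delta)^{-1}$, and let $p_t$ be the heat kernel. Uniformly in $\varepsilon$, one has $\int G=1$ and $0\le G(x)\le C|x|^{2-d}$. For a small $\kappa>0$ and $j=0,1$,
$$\int(G+|\nabla G|)e^{4\kappa|x|}\le C,\qquad\|\nabla^jp_t\|_q\le Ct^{-\frac j2-\frac d2(1-\frac1q)}.\tag{10}$$
We use Kato's inequality $\operatorname{sgn}(D)\Delta D\le\Delta|D|$. Summation by parts also gives, for any weight $w$,
$$(w^2D,-\Delta D)\ge\|\nabla(wD)\|^2-\int|\nabla w|^2D^2,\tag{11}$$
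where each bond in $|\nabla w|^2$ is shared equally between its ends.

We need three concentration results [24].

1. If a measure has density $e^{-H}$ with $H''\ge1/v$, then every 1-Lipschitz $F$ satisfies $\mathbb Ee^{t(F-\mathbb EF)}\le e^{vt^2/2}$.
2. (Borell.) Enlarging a set of Gaussian probability at least $1/4$ by a Cameron–Martin ball of radius $r$ gives probability at least $1-Ce^{-r^2/4}$.
3. (Maurey–Pisier.) For white noise of intensity at most $v$, one has $\mathbb Ee^{t(F-\mathbb EF)}\le\mathbb E\exp(\frac{\pi^2}8vt^2\|\nabla F\|^2)$.

Suppose $v\le3s^2$ and $\mathbb Ee^{a\|\nabla F\|^2}\le Ce^{Can}$ for $0\le a\le c/s^2$. Optimizing the third inequality over $t$ gives
$$\mathbb P(|F-\mathbb EF|>r)\le C\exp\big[-c\min(r^2/n,r)/s^2\big].\tag{12}$$
The same holds for a partial gradient, with $\mathbb EF$ replaced by the average over those coordinates. The hypothesis is satisfied if $\|\nabla F\|$ is bounded by the conditional mean of a variable that exceeds $C\sqrt n+r$ with probability at most $Ce^{-cr^2/s^2}$.

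## 3. Free theory of the model

Let $\zeta$ be a centred Gaussian field with independent entries and intensity at most $3s^2$. Let $Y$ be the stationary solution of $\partial_tY=(\Delta-1)Y+\sqrt{2\tau}\dot B$, whose covariance is $\tau G$. The free field is $X=G\zeta+Y$. For $\zeta=\xi$ its variance is
$$\gamma=\tau G(0)+s^2\|G\|^2=\frac{\lambda_0}{6\varepsilon^2}I(\varepsilon^2).\tag{13}$$
We shall always have $\gamma\le1/3$. For $d\ge4$, $\|G\|$ diverges as $\varepsilon\to0$. So $X$ can be of order one at each site even though $s$ is small.

These fluctuations average out on larger scales. Define
$$\Xi=\sum_g\big(|Gg|+|\nabla Gg|\big),\qquad g\in\{X,\ X^2-\gamma,\ X^3\}.$$
Writing $g=(1-\Delta)Gg$ shows that $|(g,f)|\le C\int\Xi\,(|f|+|\nabla f|)$.

The covariance of $X$ lies between $0$ and $\mathcal C=\tau G+3s^2G*G$. By Wick's rule, that of each $g$ is at most $C\mathcal C$. Since $\|\mathcal C\|_\infty\le C$ and $\|\mathcal C\|_1\le4s^2$, we have $\|\mathcal C\|_d\le Cs^{2/d}$. By (10), $G$ and $\nabla G$ are bounded in $L^{2d/(2d-1)}$. Young's inequality therefore gives
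$$\mathbb E\,\Xi^2\le Cs^{2/d}+C\big[(G+|\nabla G|)*|\mathbb EX^2-\gamma|\big]^2.\tag{14}$$

Next let $\iota=\pm1$ be constant on unit cubes. At a point whose distance from the other cubes exceeds $\rho$, the variance of $\iota G\iota\zeta-G\zeta$ is at most $Cs^2\rho^{2-d}$. Elsewhere it is bounded. Taking $\rho=s^{2/d}$, we obtain for any union $S$ of unit cubes
$$\mathbb E\|\iota G\iota\zeta-G\zeta\|_S^2\le Cs^{2/d}|S|.\tag{15}$$

## 4. Interacting theory

We begin with convex actions, on a torus or in a box with zero boundary values. Let the potential $U$, possibly site dependent, be even, with $U''\ge1$ and $|U'(y)|\le C(1+|y|^3)$. Set
$$\nu_f(d\varphi)\propto\exp\Big\{-\frac1\tau\int\Big[\frac12|\nabla\varphi|^2+U(\varphi)-f\varphi\Big]\Big\}d\varphi.$$
Let $\varphi_f$ be the stationary Langevin process of $\nu_f$, with the same noise for all $f$.

**Lemma 1.** *(i) $|\varphi_f-\varphi_{f'}|\le G|f-f'|$. (ii) If $|f|\le C$, all moments of $\varphi_{f+\zeta}(x)$ are bounded. (iii) A 1-Lipschitz function of $\varphi_{f+\zeta}$ differs from its mean by more than $r$ with probability at most $2e^{-r^2/8s^2}$.*

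*Proof.* Kato's inequality gives $(\partial_t-\Delta+1)|\varphi_f-\varphi_{f'}|\le|f-f'|$, which proves (i). Since $U'(y)-y$ is odd and increasing, the same argument gives
$$(\partial_t-\Delta+1)|\varphi_{f+\zeta}-X|\le|f|+C(1+|X|^3).$$
This proves (ii). For (iii), apply concentration first to $\nu_{f+\zeta}$ and then to $\zeta$. The thermal mean is 1-Lipschitz in $\zeta$ by (i). ∎

The nonconvex model inherits these tails.

**Lemma 2.** *Let $|\theta|\le1$. Let $\varphi$ be sampled from a quenched state, from a box with zero boundary values, or from the measure (17) below. For finitely supported $0\le w\le1$, and all $K,p,r\ge0$,*
$$\mathbb P\big(\|w(|\varphi|-K)_+\|>C_p(1+K)^{-p}\|w\|+r\big)\le Ce^{-cr^2/s^2}.\tag{16}$$

*Proof.* Take $U'(y)=y^3-\theta y+2\max(-1,\min(y,1))$. At the exterior sites of (17), take $U'(y)=y^3+y$. Then $U''\ge1$, and $U'$ differs from the true derivative of the potential by at most 2. So the measure lies stochastically between $\nu_{\xi-2}$ and $\nu_{\xi+2}$. Apply Lemma 1 to the monotone functions $\|w(\pm\varphi-K)_+\|$.

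For a quenched state, first condition on the exterior of a large box. The boundary values act as a field on the boundary layer. By Lemma 1(i), its effect vanishes as the box grows. ∎

The same comparison shows that polynomially bounded fields or boundary values give moments bounded by powers of $1/\varepsilon$.

For the rest of this section we work on a torus with $U=y^2/2+y^4/4$. Let $W(f)$ be $\tau$ times the logarithm of the partition function of $\nu_f$, and let $\mathsf m(f)=\nabla W(f)=\nu_f(\varphi)$. We compare these with the Hartree functional
$$\bar W(f)=\max_v\int\Big[fv-\frac12|\nabla v|^2-\frac{1+3\gamma}2v^2-\frac14v^4\Big].$$
Its gradient $\bar{\mathsf m}(f)$ is the maximizer, which solves $-\Delta v+(1+3\gamma)v+v^3=f$. It satisfies Lemma 1(i). If $|f|\le K$ with $K\ge1$, the maximum principle and (10) give $|\bar{\mathsf m}|+|\nabla\bar{\mathsf m}|\le CK$.

Let $\Gamma$ be a union of $n$ unit cubes. Put $w=e^{-\kappa\operatorname{dist}(\cdot,\Gamma)}$ and $\mathcal M(\zeta)=\nu_\zeta(\|w\varphi\|^2)^{1/2}$. By Lemma 1, $\mathcal M$ is 1-Lipschitz and $\mathbb E\mathcal M^2\le Cn$.

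**Lemma 3.** *Let $\iota=\pm1$ be constant along every bond that does not touch $\Gamma$, and let $f'=\iota f$ outside $\Gamma$. Then*
$$\big\|w^{-1}[\iota\mathsf m(f'+\iota\zeta)-\mathsf m(f+\zeta)]\big\|\le C\big(\mathcal M(\zeta)+\mathcal M(\iota\zeta)+\|wf\|+\|wf'\|\big).$$
*The same holds for $\bar{\mathsf m}$, with $\zeta$ and $\mathcal M$ omitted.*

*Proof.* Drive $\varphi_{f'+\iota\zeta}$ with $\iota B$, and let $D=\iota\varphi_{f'+\iota\zeta}-\varphi_{f+\zeta}$. At sites neither in nor adjacent to $\Gamma$, we have $\partial_tD=\Delta D-D-qD$ with $q\ge0$.

Apply (11) with weight $\chi/w$, where the cutoff $\chi$ vanishes within distance 1 of $\Gamma$ and equals 1 beyond distance 2. For small $\kappa$, stationarity gives
$$\mathbb E_B\|D/w\|^2\le C\,\mathbb E_B\int_{\operatorname{dist}\le3}D^2.$$
Lemma 1(i) and (10) bound the right side, and Jensen's inequality concludes. For $\bar{\mathsf m}$, use the time-independent equation. ∎

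**Lemma 4.** *Suppose $|\mathbb EX^2-\gamma|\le\delta$ everywhere. For a union $S$ of unit cubes and $K\ge1$, let*
$$\mathcal N_S(\zeta)=\sup_{|f|\le K}\|\mathsf m(f+\zeta)-G\zeta-\bar{\mathsf m}(f)\|_S.$$
*Then $\mathcal N_S$ is 2-Lipschitz and $\mathbb E\mathcal N_S^2\le CK^C(s^{2/d}+\delta^2)|S|$.*

*Proof.* Write $v=\bar{\mathsf m}(f)$ and $z=\varphi_{f+\zeta}-X-v$. Then
$$\partial_tz=\Delta z-z-\big[(X+v+z)^3-(X+v)^3\big]-\big[X^3+3v(X^2-\gamma)+3v^2X\big].$$
Test with $w^2z$, where $w=e^{-\kappa\operatorname{dist}(\cdot,S)}$. The first bracket has the sign of $z$. Since $v$ is bounded and Lipschitz, the second contributes at most $CK^C\|w\Xi\|\,\|wz\|_{H^1}$.

By (11) and stationarity, $\mathbb E_B\|wz\|^2\le CK^C\mathbb E_B\|w\Xi\|^2$. The right side does not depend on $f$, so Jensen's inequality and (14) prove the bound. The Lipschitz property follows from Lemma 1(i). ∎

## 5. Effective action and symmetry breaking

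We now prove Theorem 1(a). Take $\varepsilon=|m_0|$, so that $\theta=1$. By (2) and (13), $3\gamma\le m_*^2/|m_0^2|\le1/\theta_+$. Hence $v_0=(1-3\gamma)^{1/2}$ is bounded below.

Since $s^2\|G\|^2\le\gamma$, we can make $s$ as small as we wish. For $d\ge4$ we decrease $\varepsilon_0$, and for $d=3$ we increase $\theta_+$. In this section $o(1)$ refers to $s+\varepsilon\to0$, uniformly in the volume.

### 5.1. The auxiliary field

Let $\Lambda$ be a box made of unit cubes, inside a much larger torus. Introduce a field $u$ on $\Lambda$, and set $u=v_0$ outside. Consider the measure proportional to
$$\exp\Big\{-\frac1\tau\Big[\int\Big(\frac12|\nabla\varphi|^2+\frac12\varphi^2+\frac14\varphi^4-(2u+\xi)\varphi\Big)+\int_\Lambda u^2\Big]\Big\}d\varphi\,du.\tag{17}$$
Integrating out $u$ gives the action (7) inside $\Lambda$. Integrating out $\varphi$ gives the density $e^{-\mathcal H/\tau}$, where
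$$\mathcal H(u,\xi)=\int_\Lambda u^2-W(2u+\xi).$$
Let $F(\xi)=\tau\log\int e^{-\mathcal H/\tau}du$, so that $\nabla F=\langle\varphi\rangle$.

Define $\hat u=\varphi$ on $\Lambda$ and $\hat u=v_0$ outside. Then $u=\hat u+\omega$, where $\omega$ is a white noise on $\Lambda$ of intensity $\tau/2$, independent of $(\xi,\varphi)$. Hence
$$2u+\xi=2\hat u+\zeta,\qquad\zeta=\xi+2\omega.$$
For a large enough torus, this $\zeta$ satisfies the hypothesis of Lemma 4 with $\delta=C\varepsilon^2$.

The Hartree version of $\mathcal H$ is, up to a constant,
$$\bar{\mathcal H}(u)=\int_\Lambda u^2-\bar W(2u)=\min_v\big[\mathcal E(v)+\|v-u\|^2\big],\qquad\mathcal E(v)=\int\Big[\frac12|\nabla v|^2+\frac14(v^2-v_0^2)^2\Big].$$

### 5.2. Contours

Fix a large $K$. Let $a$ be $\hat u$ truncated to $[-K,K]$, and let $v=\bar{\mathsf m}(2a)$. Then $|v|+|\nabla v|\le CK$. Since $\bar{\mathsf m}(2v_0)=v_0$, we also have $|v-v_0|\le CKe^{-\kappa\operatorname{dist}(\cdot,\Lambda)}$.

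Put $b=(1-\eta/2)v_0$. Call a unit cube a *core* if it contains a point with $|v|<b$. Cores lie within distance $K/2$ of $\Lambda$. For small $\varepsilon$, the sign of $v$ is constant along any path that avoids them.

Thicken the cores by $K$ cubes in the maximum norm. The $*$-connected components of the resulting set are the *contours*; here cubes are $*$-adjacent if their closures meet. We use the following theorem of Kesten [25]. If $\Gamma$ is finite and $*$-connected, the cubes $*$-adjacent to $\Gamma$ in any one component of its complement form a nearest-neighbour connected set. Thus $v$ has a constant sign on each such boundary.

Suppose $v(x_0)<b$. Then $x_0$ cannot be joined to the far exterior without crossing a contour. So some contour $\Gamma$ contains or surrounds $x_0$, since otherwise a path could bypass each contour along its outer boundary. Choose $\Gamma$ outermost. Its exterior boundary then has sign $+$.

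Let $n$ be the number of cubes in $\Gamma$. Let $A$ be the union of the components of its complement that have boundary sign $-$. Put $\iota=-1$ on $A$ and $\iota=1$ elsewhere. We have $A\subset\Lambda$. Indeed, from a point outside $\Lambda\cup\Gamma$, an outward coordinate ray never enters the thickening of a core of $\Gamma$.

We now remove $\Gamma$ and gain energy. Let
$$\psi_0(x)=(1-\eta/8)v_0\prod_i\cos(x_i/R_0)\quad\text{for }|x|_\infty\le\pi R_0/2,$$
and let $\psi_0=0$ elsewhere. For a large constant $R_0$,
$$-\Delta\psi_0\le dR_0^{-2}\psi_0\le(v_0^2-\psi_0^2)\psi_0,$$
and $\psi_0\ge(1-\eta/4)v_0$ for $|x|_\infty\le3$. Let $\psi$ be the maximum of the translates of $\psi_0$ to the cores of $\Gamma$. For large $K$ it is supported in $\Gamma$, and it satisfies $-\Delta\psi\le(v_0^2-\psi^2)\psi$.

Define $v'=\max(|v|,\psi)$ on $\Gamma$ and $v'=\iota v$ elsewhere. Let $z=\min(|v|,\psi)$. Comparing bond by bond,
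$$\mathcal E(v)-\mathcal E(v')\ge\mathcal E(|v|)-\mathcal E(\max(|v|,\psi))\ge\mathcal E(z)-\mathcal E(\psi).$$
Inequality (11) has the exact form $\|\nabla z\|^2=\int z^2(-\Delta\psi)/\psi+\int\psi_x\psi_y|\nabla(z/\psi)|^2$, where the last term runs over bonds $xy$ and is nonnegative. Hence
$$\mathcal E(z)-\mathcal E(\psi)\ge\int\Big[-\frac12(\psi^2-z^2)(v_0^2-\psi^2)+\frac14(v_0^2-z^2)^2-\frac14(v_0^2-\psi^2)^2\Big]=\frac14\int(\psi^2-z^2)^2.$$
The Lipschitz bound on $v$ shows that each core contributes at least $cK^{-d}$. There are at least $cnK^{-d}$ cores. So the gain is at least $e_0n$, with $e_0=cK^{-2d}$.

Put $k_0=(v'-\iota v)1_\Lambda$, which is supported in $\Gamma$. On $\Lambda$ we have $v'-(\iota a+k_0)=\iota(v-a)$. Outside $\Lambda$ we have $|v'-v_0|\le|v-v_0|$. Therefore $\bar{\mathcal H}(\iota a+k_0)\le\bar{\mathcal H}(a)-e_0n$.

On each cube, $k_0$ is bounded and Lipschitz with constant $CK$. Given $\beta>0$, it is thus uniformly within $\beta$ of a function $k$, supported in $\Gamma\cap\Lambda$, from a deterministic family of size $e^{C(K,\beta)n}$. We obtain
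$$\bar{\mathcal H}(\iota a+k)\le\bar{\mathcal H}(a)-(e_0-CK\beta)n.\tag{18}$$
The number of possible triples $(\Gamma,A,k)$ of size $n$ is at most $e^{C(K,\beta)n}$.

### 5.3. The exact effective action

We transfer (18) to $\mathcal H$. Fix a triple, and let $w$ and $\mathcal M$ be as in Lemma 3. Let $S$ be the union of the unit cubes within a large distance $R$ of $\Gamma$. Write $\Phi_0=W(\iota\zeta)-W(\zeta)$, and use Lemma 4 with bound $CK$. Consider the conditions
$$\begin{aligned}&\|w(\hat u-a)\|\le CK^{-2d-2}\sqrt n,\qquad\mathcal M(\zeta)+\mathcal M(\iota\zeta)\le C\sqrt n,\\&\mathcal N_S(\zeta)+\mathcal N_S(\iota\zeta)+\|\iota G\iota\zeta-G\zeta\|_S\le\beta\sqrt n,\\&|\Phi_0|+|(G\iota\zeta,k)|+|(\omega,k)|\le\beta n.\end{aligned}\tag{19}$$
For small $s+\varepsilon$, each fails with probability at most $Ce^{-c'n/s^2}$, where $c'$ depends on $K,R,\beta$.

The first condition follows from Lemma 2. The next two follow from Lemmas 1 and 4, Eq. (15) and Gaussian concentration. The variable $\Phi_0$ has mean zero, and Lemma 3 bounds its gradient by $C(\mathcal M(\zeta)+\mathcal M(\iota\zeta))$, so (12) applies. The remaining terms are Gaussian. A union bound shows that (19) holds for all triples with probability $1-o(1)$.

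Define
$$\Phi(g)=W(2(\iota g+k)+\iota\zeta)-W(2g+\zeta),\qquad\bar\Phi(g)=\bar W(2(\iota g+k))-\bar W(2g).$$
Since $\iota=1$ on the support of $k$,
$$\mathcal H(\iota u+k,\iota\xi)-\mathcal H(u,\xi)=\bar{\mathcal H}(\iota a+k)-\bar{\mathcal H}(a)+2(\hat u-a+\omega,k)-\Phi(\hat u)+\bar\Phi(a).\tag{20}$$
On the segment from $a$ to $\hat u$, Lemma 3 gives $\|w^{-1}\nabla\Phi\|\le CK\sqrt n$. Thus $|\Phi(\hat u)-\Phi(a)|\le CK^{-2d-1}n$.

Next set
$$r_t=\mathsf m(2ta+\zeta)-\bar{\mathsf m}(2ta),\qquad r_t'=\mathsf m(2t(\iota a+k)+\iota\zeta)-\bar{\mathsf m}(2t(\iota a+k)).$$
Then
$$\Phi(a)-\bar\Phi(a)=\Phi_0+2\int_0^1\big[(\iota r'_t-r_t,a)+(r'_t,k)\big]dt.$$
By Lemma 3, the part of the first scalar product outside $S$ is at most $CK^2e^{-\kappa R/2}n$. By (19), its part inside $S$ is at most $CKR^{d/2}\beta n$. Also $|(r'_t,k)|\le CK\beta n$.

The total error in (18) and (20) is therefore at most
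$$Cn\big(K^{-2d-1}+K^2e^{-\kappa R/2}+KR^{d/2}\beta\big).$$
Choose $K$ large, then $R$ large, then $\beta$ small, so that this is below $e_0n/2$. If $v(x_0)<b$ and (19) holds for all triples, some triple then satisfies
$$\mathcal H(\iota u+k,\iota\xi)\le\mathcal H(u,\xi)-e_0n/2.\tag{21}$$

### 5.4. Long-range order

The map $u\mapsto\iota u+k$ preserves Lebesgue measure. Given $\xi$, the probability of (21) for a fixed triple is thus at most
$$\exp\big\{[F(\iota\xi)-F(\xi)-e_0n/2]/\tau\big\}.$$
Appendix A shows that, with probability $1-o(1)$, every pair $(\Gamma,A)$ satisfies $|F(\iota\xi)-F(\xi)|\le e_0n/4$. Summing over triples gives $\mathbb P(v(x_0)<b)=o(1)$, uniformly in $x_0\in\Lambda$.

Given $u$ and $\xi$, the mean of $\varphi$ is $\mathsf m(2\hat u+\zeta)$. For a unit cube $Q\subset\Lambda$, Lemmas 1, 2 and 4 give
$$\mathbb E\int_Q\langle\varphi\rangle\ge\mathbb E\int_Qv-CK^{-1}-o(1)\ge(1-\eta)v_0|Q|,$$
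provided $K$ was chosen large enough.

Average the joint law of $(\xi,\varphi)$ over translations in $\Lambda$, and let $\Lambda$ grow. Lemma 2 gives tightness and uniform integrability. The Gibbs kernels are local and continuous, so any limit defines a translation-covariant quenched state with $\mathbb E\langle\varphi_0\rangle\ge(1-\eta)v_0$. Reversing the signs of $\xi$ and $\varphi$ gives the second state. Since $\varepsilon^2v_0^2\ge|m_0^2|-m_*^2$, this proves Theorem 1(a).

## 6. Symmetry restoration

Now take $\varepsilon=m_*$, so that $\gamma=1/3$ and $-1\le\theta\le\theta_-$, and let $\lambda_0\to0$. By (3) and (8), $\varepsilon^d\le\tau\le C\varepsilon^2$. For $d=3$, $s$ tends to a positive constant. For $d\ge4$, $s\to0$ and $\log(1/\varepsilon)\le Cs^{-2}$. We say that an event has *overwhelming probability* if it fails with probability at most $\exp(-\varepsilon^{-c})$.

### 6.1. Local stability

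Let $Q\subset Q'\subset Q^+$ be concentric cubes of sides $R,2R,3R$, centred at the origin. Put $X_t=G(\xi1_{Q^+})+Y_t$ and $p=6d$. For $B\ge1$ let $B'=C_1B^9$, where $C_1(d)$ is fixed in the proof of Lemma 6.

Call a field $X$ *regular* if its $L^p$ norm on every unit cube of $Q^+$ is at most $B$, and
$$\tfrac12\|\nabla f\|^2+3\|(X+v)f\|^2\ge\Theta\|f\|^2\tag{22}$$
for all $f$ supported in $Q'$ and all $v$ with $|v|+|\nabla v|\le B'$ there. The next lemma is proved in Appendix B.

**Lemma 5.** *For $d\ge4$, take $\Theta=1-\eta/2$, $B$ a large constant and $\log(1/s)\le R\le\log^2(1/\varepsilon)$. Then $X_0$ is regular except with probability $\exp(-s^{-c})$.*

*For $d=3$, take $R$ a large constant, $B=\log R$ and $\Theta=(\log R)^{-C}$. For small $\varepsilon$, $X_0$ is regular except with probability $1/R$.*

For $d=3$ we set $\theta_-=\Theta/2$. In every dimension, $\kappa_1=(\Theta-\theta_-)/2$ is then positive and independent of $\varepsilon$.

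Call $\xi$ *admissible* on $Q^+$ if, given $\xi$, the field $X_0$ is regular with probability at least $1/2$. The probability of being inadmissible is at most twice that in Lemma 5.

**Lemma 6.** *Let $\varphi,\varphi'$ solve (9), with the same noise and arbitrary initial data, in a box $\Lambda\supset Q^+$ of side at most $C\log^2(1/\varepsilon)$. Let their fields $\xi,\xi'$ and boundary values be bounded by $2\varepsilon^{-d}$. Suppose that $\xi$ is admissible and that $\xi'=\xi+k$ on $Q^+$, where either*

- *$|k|\le1$, in which case put $X'=X$; or*
- *$d\ge4$ and $\|k\|\le s^{1-1/p}$, in which case put $X'=X+G(k1_{Q^+})$.*

*With overwhelming probability, the following holds for $3\le t\le R$. The fields $X,X'$ have $L^p$ norm at most $2B$ on unit cubes, and $|\varphi-X|,|\varphi'-X'|\le B'$ on $Q'$. Moreover, $q=\varphi^2+\varphi\varphi'+\varphi'^2-\theta$ satisfies*
$$\tfrac34\|\nabla f\|^2+\int qf^2\ge\kappa_1\|f\|^2\tag{23}$$
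*for all $f$ supported in $Q'$. This also holds with $\varphi'$ replaced by $X$.*

*Proof.* The Cameron–Martin unit ball of $Y_t$ has $L^2$ radius at most $\sqrt\tau$ and $L^\infty$ radius at most 1. Its $L^p$ radius is therefore at most $\tau^{1/p}$. Apply Borell's inequality with $r=\tau^{-1/2p}$, on a time grid whose mesh is a high power of $\varepsilon$. Between grid times use the Gaussian modulus of continuity. With overwhelming probability, $|Y|\le1/\varepsilon$ on $\Lambda\times[0,R]$, and every $X_t$ is within $L^p(Q^+)$ distance $o(1)$ of a regular field.

In the second case, $\|Gk\|\le\|k\|$ and $\|Gk\|_\infty\le\|k\|/s$. So $\|X'-X\|_p\le s^{1/p}$, and the same is true of $X'$.

Let $v=\varphi-X$. In $Q^+$,
$$\partial_tv=\Delta v+X+\theta\varphi-\varphi^3,\qquad(\partial_t-\Delta+1)|v|+\tfrac14|v|^3\le C(1+|X|^3).\tag{24}$$
The analogous inequality holds for $\varphi-Y$ in $\Lambda$, with $|\xi|$ added on the right. Comparison with $C(\varepsilon^{-d}+t^{-1/2})$ gives $|\varphi|\le C\varepsilon^{-d}$ for $t\ge1$.

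Let $r_i$ be the distances to the faces of $Q^+$. For a large constant $C_2$, the function
$$C_2\Big[1+(t-1)^{-1/2}+\sum_i(r_i+\varepsilon)^{-d-1}\Big]$$
is a supersolution of $(\partial_t-\Delta)y+y^3/4=0$. It dominates $|v|$ on the parabolic boundary of $Q^+\times[1,R]$. Add to it $(\partial_t-\Delta+1)^{-1}$ applied to the right side of (24), restricted to this cylinder. By (10), the added term is at most $CB^3$. Hence $|v|\le CB^3$ at distance at least 1 from the parabolic boundary.

The forcing in the equation for $v$ now has $L^{2d}$ norm at most $CB^9$ on unit cubes. Interior regularity, which follows from the heat-kernel bounds, gives $|v|+|\nabla v|\le C_1B^9$ on $Q'\times[3,R]$. The argument for $\varphi'-X'$ is identical.

Finally, $q\ge3[(\varphi+\varphi')/2]^2-\theta$. The field $(\varphi+\varphi')/2$ is the sum of a regular field, a function $v$ allowed in (22), and an error $y$ with $\|y\|_p=o(1)$. Sobolev's inequality gives $\|yf\|\le o(1)\|f\|_{H^1}$, so (22) implies (23). The same reasoning applies to $(\varphi+X)/2$. ∎

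Let $w=\chi e^{-\kappa_2|x|_\infty}$. Here $\kappa_2=c\kappa_1$ is small, and $\chi$ cuts off within unit distance of $\partial Q'$. If $\partial_tD=\Delta D-qD+J$, then (11) and (23) give
$$\tfrac12\partial_t\|wD\|^2+\tfrac14\|\nabla(wD)\|^2+\tfrac{\kappa_1}2\|wD\|^2\le Ce^{-2\kappa_2R}\|D\|_{Q'}^2+(J,w^2D).\tag{25}$$
When $J\le0$, this also holds for $D_+$, without the last term.

We apply this to a small uniform shift of the field. For $d\ge4$, take $\alpha=s^2$ and $R=C\log(1/s)$ with $C$ large. For $d=3$, take $\alpha=R^{-2}$.

**Lemma 7.** *If $k=\alpha$ in Lemma 6, then on the same event $\varphi\le\varphi'$ on $Q$ at time $R$.*

*Proof.* The difference $D=\varphi-\varphi'$ has $J=-\alpha$ and $|D|\le2B'$. Integrate (25), and then use local $L^2$–$L^\infty$ smoothing, which applies because $q\ge-1$. Within unit distance of $Q$, and for $R-1\le t\le R$, this gives
$$D\le\delta:=CB'R^{d/2}\kappa_1^{-1/2}e^{-\kappa_2R/4}.$$

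Use the Feynman–Kac formula over the last time interval, of length $t_1=cB^{-C}$. Stop the walk when it has moved a unit distance. By (10) and the $L^p$ bounds, the expected integral of $|q|$ along the walk is at most $CB^Ct_1^{1/2}$. So with probability at least $1/2$, the walk is not stopped and this integral is at most 1. Therefore
$$D(x,R)\le e\delta-\alpha t_1/2e,$$
which is negative for our choices of $R$ and $\alpha$. ∎

### 6.2. Influence of the boundary

Let $\Lambda$ have side $L$, with $CR\le L\le\log^2(1/\varepsilon)$. Let $\langle\cdot\rangle^\pm_\Lambda$ denote the measures with boundary values $\pm\varepsilon^{-d}$. We claim that, for $x$ in the middle half of $\Lambda$,
$$\mathbb E\big[\langle\varphi_x\rangle^+_\Lambda-\langle\varphi_x\rangle^-_\Lambda\big]\le\varepsilon^{-C}e^{-cL}.\tag{26}$$
Since only expectations occur, the two terms may use different copies of the disorder.

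Partition $\Lambda$ into cubes of side $R$. On one cube, the laws of $\xi$ and $\xi+\alpha$ are at total variation distance at most $\alpha R^{d/2}/s$. Independently on each cube, couple two white noises $\xi,\tilde\xi$ so that $\tilde\xi=\xi+\alpha$ except with this probability.

Call $Q$ *good* if $Q^+\subset\Lambda$, $\tilde\xi=\xi+\alpha$ on $Q^+$, and $\xi$ is admissible on $Q^+$. The cubes of the outer layer are bad. Any other cube is bad with probability at most $s^{1/2}$ for $d\ge4$, and at most $CR^{-1/2}$ for $d=3$. In both cases this is as small as we wish, and at most $e^{-cR}$ with $c$ independent of $\varepsilon$. Cubes at distance three or more are independent.

Let $\mathcal B$ be the $*$-connected bad cluster of the outer layer. It is determined by the variables on $\mathcal S$, the set of cubes within distance two of $\mathcal B$. Put $\xi'=\tilde\xi$ on $\mathcal S$ and $\xi'=\xi$ elsewhere. Conditioning on $\mathcal S$ shows that $\xi'$ is again a white noise.

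Let $\Sigma$ consist of the cubes at distance one from $\mathcal B$, and let $V=\Lambda\setminus(\mathcal B\cup\Sigma)$. Every cube of $\Sigma$ is good, so $\xi'=\xi+\alpha$ on its neighbours. In particular $\xi'\ge\xi$ on $V$. The boundary of $V$ lies in $\Sigma$. Counting bad paths shows that $x\in V$ except with probability $e^{-cL}$.

Given $(\xi,\xi')$, start $\varphi$ from the plus measure with field $\xi$, and $\varphi'$ from the minus measure with field $\xi'$. Run (9) with the same noise until time $R$. Both laws are preserved. With overwhelming probability the fields are bounded by $2\varepsilon^{-d}$ and, by Lemma 7, $\varphi\le\varphi'$ on $\Sigma$.

On that event, FKG orders the two conditional means of $\varphi_x$ given the spins outside $V$. The Cauchy–Schwarz inequality bounds the contribution of the exceptional events. This proves (26).

### 6.3. Uniqueness and decay of correlations

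Sample $\varphi,\varphi'$ independently, now with the same disorder, and put $D=\varphi-\varphi'$. Let $J_0=\varepsilon^{d-2}/\tau$. Open each bond $xy$ independently with probability $1-\exp[-J_0(D_xD_y)_+]$.

The Gibbs weight depends on the signs of $D$ only through the factors $e^{J_0D_xD_y/2}$. A closed bond therefore carries the weight $e^{-J_0|D_xD_y|/2}$. It follows that exchanging $\varphi$ and $\varphi'$ on an open cluster that avoids the boundary preserves the joint law.

Say that a box of side $L$ is *crossed* if an open path joins its middle third to its boundary. Given the spins, the probability of a crossing with $D>0$ is increasing in $D$. Among boundary values bounded by $\varepsilon^{-d}$, it is thus largest for the pair $(\varepsilon^{-d},-\varepsilon^{-d})$. Crossings with $D<0$ are symmetric.

For this extremal pair, the exchange gives $\langle D_y\rangle=\langle|D_y|1_{y\leftrightarrow\partial}\rangle$. Looking at the first bond of a path,
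$$\mathbb P(x\leftrightarrow\partial)\le J_0\sum_{y\sim x}\mathbb E\langle|D_x||D_y|1_{y\leftrightarrow\partial}\rangle\le\varepsilon^{-C}\sum_{y\sim x}\big(\mathbb E\langle D_y\rangle\big)^{1/2}.$$
Take $L=C\log(1/\varepsilon)$ with $C$ large. By (26), the crossing probability, maximized over these boundary values, has disorder average at most $e^{-cL}$.

Now let each replica come from a quenched state, or from a box with zero boundary values that contains the ball of radius $r\ge CL$ about the origin. An open path from the origin to distance $r$ crosses a chain of $j\ge cr/L$ boxes on a grid of spacing $L/3$. There are at most $C^j$ such chains. Each contains $cj$ boxes at positive distance from one another.

There are two possibilities.

- At least half of these boxes have a boundary spin larger than $\varepsilon^{-d}$ in modulus. Apply Lemma 2 with $w$ the indicator of one such site per box. Even after summing over the sites, the probability is at most $\exp(-cj\varepsilon^{-d})$.
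- At least half are crossed and have bounded boundary spins. By the Markov property and the independence of the disorder in disjoint boxes, the probability is at most $C^je^{-cLj}$.

Consequently, for all $r$,
$$\mathbb P(0\text{ is connected to distance }r)\le\varepsilon^{-C}e^{-cr}.\tag{27}$$

A quenched state exists by the tightness in Lemma 2. By (27), all clusters are finite, so the exchange shows that any two quenched states coincide. Sign symmetry then gives $\mathbb E\langle\varphi_0\rangle=0$. The exchange also gives
$$\langle\varphi_0;\varphi_x\rangle=\tfrac12\langle D_0D_x1_{0\leftrightarrow x}\rangle,$$
whose disorder average decays by (27) and Lemma 2.

Finally, pair the infinite-volume state with the zero boundary measure in a centred box $\Lambda$ of side $r$. This yields
$$\mathbb E\big[(\langle\varphi_0\rangle-\langle\varphi_0\rangle_\Lambda)^2\big]\le\varepsilon^{-C}e^{-cr}.\tag{28}$$
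The variables $\langle\varphi_x\rangle_\Lambda$ are centred, and they are independent for disjoint boxes. So the disconnected function decays as well. This proves Theorem 1(b).

## 7. RFIM propagators

We prove Theorem 2. Choose $\eta$ with $\theta\le1-\eta$. Take $R=\log^2(1/\varepsilon)$ and $\Lambda=Q^+$, with zero boundary values. Let $g=(1-\theta-\Delta)^{-1}f$. Both $g$ and $\nabla g$ decay exponentially, and we take $\kappa_2$ much smaller than their decay rate. Define
$$\Psi(\xi)=(\langle\varphi\rangle_\Lambda,f)-(\xi,\chi g).$$
We shall show that $\mathbb E\Psi^2=o(s^2)$.

Put $\bar w=e^{-\kappa_2|x|_\infty}$. By (14), Lemma 5 and Markov's inequality, there is a set $\mathcal G$ of probability at least $3/4$ on which $\xi$ is admissible, $|\xi|\le\varepsilon^{-d}$, and $\mathbb E_B\|\bar w\Xi\|^2=o(1)$.

Fix $\xi\in\mathcal G$ and $k$ with $\|k\|\le s^{1-1/p}$. Let $\varphi,\varphi'$ be stationary solutions of (9) for $\xi$ and $\xi+k$, with the same noise. Put $D=\varphi'-\varphi$. Testing its equation with $\chi g$, and using the stationarity of both marginals, gives
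$$\Psi(\xi+k)-\Psi(\xi)=-\mathbb E_B\big((q+\theta-1)D,\chi g\big)+O(e^{-cR}).\tag{29}$$
We average this identity over $t\in[R-1,R]$. All moments are polynomial in $1/\varepsilon$, so the exceptional event of Lemma 6 contributes $O(e^{-cR})$.

Outside that event, (25) with $J=k$ gives
$$\sup_{R-1\le t\le R}\|wD\|^2+\int_{R-1}^R\|wD\|_{H^1}^2\,dt\le C\|k\|^2+e^{-cR}.\tag{30}$$
The remainder $v=\varphi-X$ satisfies
$$\partial_tv=\Delta v-(\varphi^2+\varphi X+X^2-\theta)v+(1+\theta)X-X^3.$$
Its forcing contributes at most $C\|\bar w\Xi\|\,\|wv\|_{H^1}$ to (25). So $wv$ tends to zero in mean square at these times.

Both $v$ and $D$ are bounded in $L^p$ on unit cubes. By interpolation, they tend to zero in $L^4$ on each fixed cube. Since $3\gamma=1$,
$$q+\theta-1=3(X^2-\gamma)+\mathcal R,\qquad|\mathcal R|\le C(|X|+|v|+|D|)(|v|+|D|).$$
Hence $\|\bar w\mathcal R\|_{Q'}$ tends to zero in mean square. The scalar product in (29) is at most
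$$C\big(\|\bar w\Xi\|+\|\bar w\mathcal R\|_{Q'}\big)\|wD\|_{H^1}.$$
Together with (30), this gives, uniformly in $\xi\in\mathcal G$ and $k$,
$$|\Psi(\xi+k)-\Psi(\xi)|\le o(1)\|k\|+s^2.\tag{31}$$

The function $\Psi$ is odd. So each of the sets $\mathcal G\cap\{\pm\Psi\le0\}$ has probability at least $1/4$. Borell's inequality and (31) give
$$\mathbb P\big(|\Psi|>o(1)sr+s^2\big)\le Ce^{-r^2/4},\qquad r\le s^{-1/p}.$$
Lemma 2 gives $\mathbb E\Psi^4\le C$, which controls the remaining tail. Thus $\mathbb E\Psi^2=o(s^2)$. By (28), the infinite-volume state satisfies
$$s^{-1}\big[(\langle\varphi\rangle,f)-(\xi,g)\big]\to0\quad\text{in mean square}.$$

In the original units, $m_*^2\langle\phi_f\rangle=\sigma(\langle\varphi\rangle,f)/s$. This proves the Gaussian limit and the second formula in (6). Gaussian integration by parts gives
$$m_*^2\,\mathbb E\langle\phi_f;\phi_f\rangle=s^{-2}\,\mathbb E\big[(\langle\varphi\rangle,f)(\xi,f)\big]=(g,f)+o(1),$$
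which proves the first formula.

## 8. Conclusions

We have proved that the weakly coupled continuous RFIM has a symmetry-restoration transition in every dimension $d\ge3$, at every fixed disorder strength. Its position is given by Eq. (2), asymptotically for $d\ge4$ and up to constants for $d=3$. Since $m_*^2$ increases with $\sigma$, disorder drives the system towards the symmetric phase. The three-dimensional exponent $2/3$ is the value of $2/(6-d)$ dictated by the Ginzburg parameter (8).

These results change the strong-disorder picture of Ref. [1]. At weak coupling, the relevant comparison is between $m_0^2$ and $-m_*^2$, and the ratio $\sigma^2/m_0^2$ sets no threshold. The shifted vacua found there for the moments of the partition function do not appear in the quenched state when $m_0^2>-\theta_-m_*^2$. For $d\ge4$, the propagator that Ref. [1] obtains at tree level for weak disorder also holds in the interacting theory with $\sigma^2\gg|m_0^2|$. Its squared mass is $m_0^2+m_*^2$, which softens linearly towards the transition.

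The limit $\lambda_0\to0$ is taken before the transition is approached. We therefore do not determine the order of the transition or its critical exponents at fixed $\lambda_0$. In three dimensions, it also remains open whether the two constants $\theta_\pm$ can be made to coincide.

## Appendix A. Fluctuations of the free energy

We adapt the coarse graining of Refs. [6, 15] to unbounded spins. Write $\xi^A$ for $\xi$ with its sign reversed on $A$.

Let $A$ and $A'$ differ on a set $E$ of at most $N$ unit cubes. Then $F(\xi^A)$ and $F(\xi^{A'})$ have the same conditional mean given the disorder outside $E$. The partial gradient of $F$ on $E$ is bounded by $\langle\|\varphi\|_E\rangle$. Lemma 2 and (12) therefore give
$$\mathbb P\big(|F(\xi^A)-F(\xi^{A'})|>r\big)\le C\exp\big[-c\min(r^2/N,r)/s^2\big].\tag{A1}$$

Fix $n$, and regard unit cubes as sites. The set $A$ has at most $2dn$ boundary bonds, all touching $\Gamma$. Let $A_j$ be the union of the dyadic cubes of side $2^j$ that are at least half filled by $A$. The $L^1$ Poincaré inequality on each such cube gives $|A_j\triangle A|\le C2^jn$.

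Consider two adjacent dyadic cubes that separate $A_j$ from its complement. The set $A$ fills between one quarter and three quarters of their union. By relative isoperimetry, this union contains at least $c2^{j(d-1)}$ boundary bonds of $A$. Hence $A_j$ has at most $N_j=\lfloor Cn2^{-j(d-1)}\rfloor$ boundary faces. It is empty once $N_j=0$.

A walk of at most $3n$ steps from $x_0$ visits all of $\Gamma$. Each boundary face of $A_j$ is specified by a nearby position of this walk and one of boundedly many further choices. Listing these positions in order, the number of possible sets $A_j$ is at most
$$\big[C(1+n/N_j)\big]^{dN_j}\le\exp\big[C(j+1)n2^{-j(d-1)}\big].$$

Apply (A1) to each possible pair $(A_j,A_{j+1})$, with $r=e_0n/[8(j+1)^2]$. The failure probability for one pair is at most
$$C\exp\big[-ce_0^2\,n2^{-j}(j+1)^{-4}/s^2\big].$$
For $d\ge3$ and small $s$, this exponent dominates the entropy, uniformly in $j$.

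Only scales with $2^{j(d-1)}\le Cn$ occur, so $n2^{-j}\ge c\sqrt n$. The sum of the failure probabilities over $j$ and $n$ thus tends to zero with $s$. When no failure occurs, telescoping gives $|F(\xi^A)-F(\xi)|\le e_0n/4$.

## Appendix B. Proof of Lemma 5

As a function of the underlying standard Gaussian variables, $X_0$ has Lipschitz constant at most $2s$ in $L^2$ and at most 1 in $L^\infty$. Its Lipschitz constant in $L^p$ is therefore at most $Cs^{2/p}$. The $L^p$ norm on a unit cube has bounded mean. So concentration and a union bound give the required $L^p$ estimates in both cases. It remains to prove (22).

**The case $d\ge4$.** On $Q'$ we have $3\mathbb EX^2=1-o(1)$. Choose $M$ such that $\mathbb E\min(3X^2,M)\ge1-\eta/8$. A centred Gaussian density is symmetric and unimodal, so the same bound holds for $X+y$, for every constant $y$.

Partition $Q'$ into cubes of a small fixed side $\rho$. The average of $\min(3(X+y)^2,M)$ over one such cube has Lipschitz constant $C(M,\rho)s$. Take a union bound over the cubes and over a fine finite net of $y\in[-B',B']$. Each allowed $v$ varies by at most $CB'\rho$ on a cube. Thus, except with probability $\exp(-s^{-c})$, the function
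$$\mathcal V=\min(3(X+v)^2,M)$$
has average at least $1-\eta/4$ on every cube, for every allowed $v$.

On each cube, the $L^1$ Poincaré inequality applied to $f^2$ gives
$$\int\mathcal Vf^2\ge(1-\eta/4)\|f\|^2-CM\rho\|f\|\,\|\nabla f\|.$$
For small $\rho$, summing over cubes proves (22).

**The case $d=3$.** In each unit cube of $Q'$, place $c\rho^{-3}$ disjoint smooth bumps $\chi_j$ of height one and width $\rho=B'^{-3}$. We have
$$\big(G(\xi1_{Q^+}),(1-\Delta)\chi_j\big)=(\xi,\chi_j).$$
These are independent Gaussians with standard deviation of order $\rho^{3/2}$. Except with probability $R^{-5}$, one of them exceeds $c\rho^{3/2}$ in modulus.

The contribution of $Y$ tends to zero with $\tau$. Every allowed $v$ satisfies
$$|(v,(1-\Delta)\chi_j)|\le CB'\rho^2\ll\rho^{3/2}.$$
Since $\|(1-\Delta)\chi_j\|\le C\rho^{-1/2}$, the $L^2$ norm of $X+v$ on the unit cube is at least $c\rho^2$.

Let $\mathcal V=\min((X+v)^2,1)$. On this cube,
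$$\int(X+v)^2\le\int\mathcal V+\|X+v\|_4^2\Big(\int\mathcal V\Big)^{1/2}.$$
Hence $\int\mathcal V\ge(\log R)^{-C}$. The Poincaré inequality on the cube gives
$$\tfrac12\|\nabla f\|^2+\int\mathcal Vf^2\ge c\Big(\int\mathcal V\Big)\|f\|^2.$$
A union bound over the $CR^3$ unit cubes, followed by summation, proves (22). ∎
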